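\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Var}{\mathop{\rm Var}}
\newcommand{\stat}[1]{\medskip\noindent{\bf #1}\hspace{0.5cm}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
{\bf Self-organization of Eulerian walkers as first-passage percolation}\\
\vspace*{1cm}
{\bf Abstract}
\end{center}
The transient dynamics of a self-directing walk that keeps returning to every site is shown to be exactly a first-passage percolation, on any graph. The spanning tree built by the walk is a tree of geodesics. For independent uniform arrows on the square lattice, its branches have linear length and the passage times have sublinear variance. The region visited in $t$ steps, of radius of order $t^{1/3}$, lies within $O(t^{1/6}\sqrt{\log t})$ of its limit shape.

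\vspace*{1cm}
The self-directing walk of Priezzhev \cite{Pr}, now called the Eulerian walker or rotor walk, is one of the few models of self-organized criticality with an exactly known steady state. Its addition operators $a_i$ commute, and its recurrent configurations are the $\det\Delta$ spanning trees of the lattice \cite{Pr,PDDK,HLMPPW}. These results describe the end of the evolution. They leave open how a tree emerges from a transient configuration.

For one particle among uniformly random arrows on the square lattice, it was predicted in \cite{PDDK} that the organized region has radius of order $t^{1/3}$ after $t$ steps. The lower bound on its size is due to Florescu, Levine and Peres \cite{FLP}. Bou-Rabee and Peres \cite{BP} recently proved the prediction and showed that the region has a limit shape. They introduced a passage time obeying the triangle inequality and applied the subadditive ergodic theorem, which gives no rate of convergence. In the simulations of Kapri and Dhar \cite{KD}, the width of the boundary grows as the radius to the power $0.40\pm0.06$. For a randomly perturbed periodic background, Dandekar \cite{Dan} found Tracy--Widom fluctuations through a mapping to a solvable height model.

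In this Letter, I show that the passage time is exactly a shortest-path distance with local weights $0$, $1$ or $2$ (Theorem 1). This extends the description of recurrent configurations in \cite{Pr} to all configurations. I then deduce bounds on the shape of the tree, on the fluctuations, and on the error in the shape theorem of \cite{BP} (Theorems 2--4). In particular, the width exponent is at most $1/2$.

Consider a connected graph with finite degrees $d(x)$ and no loops. Multiple bonds are allowed. Each bond consists of two opposite directed edges, and the edges leaving each site are cyclically ordered. A configuration $\rho$ places an arrow on one outgoing edge $e_x$ at every site $x$. A particle at $x$ advances the arrow to the next edge and steps along it.

Call $\rho$ {\it confining} if a particle started in $\rho$ at any site visits every site infinitely often. On a finite graph every configuration is confining. Fix a confining $\rho$. The walk from a site $o$ is divided into {\it circuits}, each consisting of $d(o)$ returns to $o$. Let $T(o,x)$ be the number of circuits completed before the first visit to $x$, and let
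$$A_n(o)=\{x:\ T(o,x)<n\}$$
be the set visited in $n$ circuits.

Number the edges leaving $x$ by $\nu(e)=1,\dots,d(x)$ in the order in which they will be used, so that $\nu(e_x)=d(x)$. For an integer function $u$ on the sites and an edge $e$ leaving $x$, put
$$N_u(e)=\left\lfloor\frac{u(x)-\nu(e)}{d(x)}\right\rfloor+1 .$$
When $u(x)\ge0$, this is the number of times $e$ is used in $u(x)$ departures from $x$. The values $N_u(e)$ on the edges leaving $x$ add up to $u(x)$. We call $u$ {\it balanced} if, for every $x$, the values on the edges entering $x$ also add up to $u(x)$. The odometer of a closed walk, which counts the departures from each site, is balanced. Since $N_{u+d}=N_u+1$, adding a multiple of the degree function $d$ preserves balance.

The {\it arrow of $u$} at $x$ is the edge $e$ with $\nu(e)\equiv u(x)$ modulo $d(x)$. For this edge,
\begin{equation}\label{last}
v(x)<u(x)\quad\Longrightarrow\quad N_v(e)<N_u(e).
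\end{equation}
The next lemma is a form of the comparison of odometers by last exits used in \cite{KL,FL}.

\stat{Lemma 1} Let $u$ and $v$ be balanced, and let $S=\{x: v(x)<u(x)\}$ be finite. Then the arrow of $u$ at any site of $S$ points to a site of $S$, and $\max(u,v)$ is balanced.

Proof: By balance, the sum of $N_u-N_v$ over the edges leaving $S$ equals its sum over the edges entering $S$. The first sum has nonnegative terms and the second has nonpositive terms. Hence $N_u=N_v$ on every edge with exactly one end in $S$. By (\ref{last}), no arrow of $u$ leaves $S$. Also, $N_{\max(u,v)}$ agrees with $N_u$ on all edges incident to a site of $S$, and with $N_v$ on all edges incident to a site outside $S$. So $\max(u,v)$ is balanced.

\medskip
Let $\cal B$ be the set of nonnegative balanced functions of finite support. For directed edges $e$ and $f$, define
\begin{equation}\label{delta}
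\delta(e,f)=\sup_{v\in\cal B}\,[N_v(e)-N_v(f)].
\end{equation}
Clearly $\delta\ge0$, $\delta(e,e)=0$, and $\delta$ obeys the triangle inequality. If $e$ and $f$ leave the same site, then $\delta(e,f)\le1$.

To find the dynamical meaning of $\delta$, start a particle at the tail $y$ of $e$. Let $v^e_k$ be its odometer at the first return to $y$ after the $k$th passage along $e$, and put $v_0^e=0$.

\stat{Lemma 2} For all $e$, $f$ and $k\ge0$,
\begin{equation}\label{odo}
N_{v^e_k}(f)=(k-\delta(e,f))^+ .
\end{equation}

Proof: Write $v_k=v^e_k$. We first check the least action principle: every balanced $v\ge0$ with $N_v(e)\ge k$ satisfies $v\ge v_k$. The inequality holds at $y$. Suppose that the count of departures first exceeds $v$ at a site $x\ne y$. The particle has then arrived at $x$ exactly $v(x)+1$ times. But so far it has used each edge $f$ at most $N_v(f)$ times, which allows only $v(x)$ arrivals. This is a contradiction.

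Applying the principle to $v_k+d$ gives $v_{k+1}\le v_k+d$. The function $(v_{k+1}-d)^+$ is balanced by Lemma 1, so the principle also gives $v_k\le(v_{k+1}-d)^+$. Therefore $v_k=(v_{k+1}-d)^+$.

The numbers $n_k=N_{v_k}(f)$ thus satisfy $n_0=0$ and $n_k=(n_{k+1}-1)^+$. They tend to infinity because $\rho$ is confining. Hence $n_k=(k-D)^+$ for some integer $D\ge0$. Any $v\in\cal B$ with $N_v(e)=k$ dominates $v_k$, so $N_v(e)-N_v(f)\le D$. Equality holds for $v=v_D$. Thus $D=\delta(e,f)$.

\medskip
The odometer after $n$ circuits from $o$ is $u_n=v_n^{e_o}$. By (\ref{odo}), an edge $f$ is first used in circuit $\delta(e_o,f)+1$ and is used once in each later circuit. This recovers the regularity of circuits found in \cite{FLP}. It also shows that
\begin{equation}\label{Tmin}
T(o,x)=\min\{\delta(e_o,f):\ f\mbox{ leaves }x\}.
\end{equation}
Consequently $T+1$ obeys the triangle inequality, as in \cite{BP}. Since $T$ vanishes for neighbours, it is at most the graph distance, and it changes by at most one when either argument moves to a neighbour.

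Let $b(x)$ be the arrow at $x$ at the end of the circuit in which $x$ is first visited. Each later circuit turns this arrow through one full rotation. So $b(x)$ is the arrow of $u_n$ for all $n>T(o,x)$, and
\begin{equation}\label{Tb}
\delta(e_o,b(x))=T(o,x),\qquad b(o)=e_o .
\end{equation}
For $x\ne o$, the edge $b(x)$ is a last exit, and its head is either $o$ or a site that was left later. These edges therefore form a spanning tree directed to $o$. Its path $o=y_0,y_1,\dots,y_\ell=x$ will be called the {\it branch} of $x$.

Call a pair of edges $(e,e')$ a {\it link} if $e'$ ends at the tail of $e$, and give it the weight $w(e,e')=\delta(e,e')$. A {\it chain} is a sequence of edges in which consecutive pairs are links. An example is $b(y_0),\dots,b(y_\ell)$.

\stat{Theorem 1} Let $\rho$ be confining. The weight $w(e,e')$ is $0$, $1$ or $2$, and it is determined by the initial arrows in $A_2(y)$, where $y$ is the tail of $e$. For all sites $o$ and $x$,
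\begin{equation}\label{fpp}
T(o,x)=\min\sum_{i=0}^{k-1}w(f_i,f_{i+1}),
\end{equation}
where the minimum is over chains $f_0,\dots,f_k$ with $f_0=e_o$ and $f_k$ leaving $x$. The minimum is attained on the branch of $x$.

Proof: Let $g$ be the reverse of $e'$. It leaves $y$, so $\delta(e,g)\le1$. The head of $g$ is visited in $v^g_1$, so all edges leaving it are used in $v_2^g$. By (\ref{odo}), $\delta(g,e')\le1$. Hence $w(e,e')\le2$, and (\ref{odo}) gives $w(e,e')=2-N_{v^e_2}(e')$. This number is read off from the first two circuits from $y$, which involve only the arrows in $A_2(y)$.

By (\ref{Tmin}) and the triangle inequality, every chain has total weight at least $T(o,x)$. Put $f_i=b(y_i)$. It remains to show that
\begin{equation}\label{tight}
w(f_i,f_{i+1})=T(o,y_{i+1})-T(o,y_i).
\end{equation}
By (\ref{odo}) and (\ref{Tb}), the right side equals $N_u(f_i)-N_u(f_{i+1})$ for $u=u_n$ and all large $n$. So it is at most the left side.

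Suppose that it is strictly smaller, and choose $v\in\cal B$ giving a larger difference in (\ref{delta}). Take $n$ so large that $m=N_u(f_i)-N_v(f_i)\ge0$, and put $v'=v+md$. Then
$$N_{v'}(f_i)=N_u(f_i),\qquad N_{v'}(f_{i+1})<N_u(f_{i+1}).$$
The set $S=\{v'<u\}$ is finite because $v'\ge0$, and it contains $y_{i+1}$. The arrow of $u$ at $y_{i+1}$ points to $y_i$, so $y_i\in S$ by Lemma 1. The arrow of $u$ at $y_i$ is $f_i$, so (\ref{last}) gives $N_{v'}(f_i)<N_u(f_i)$. This contradiction proves (\ref{tight}), and summation gives (\ref{fpp}).

\medskip
To compare with \cite{Pr}, take the $L\times L$ lattice and merge its exterior into one site $s$. A circuit from $s$ acts on the arrows as the product $E$ of the operators $a_i$ over the boundary, with corners counted twice. Then
\begin{equation}\label{depth}
E^n\rho\ \mbox{ is a spanning tree}\quad\Longleftrightarrow\quad n\ge\max_f\delta(e_s,f).
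\end{equation}
Indeed, the right side says that circuit $n+1$ uses every edge. Such a circuit leaves the arrows unchanged, and at its end they are last exits, so they form a tree. Conversely, suppose that a circuit starts from a tree. Apply Lemma 1, for that configuration, to $d$ and the odometer of the circuit. The set of sites not fully rotated is closed under the arrows and avoids $s$, so it is empty.

Thus the $\det\Delta$ recurrent configurations are those for which $\delta(e_s,\cdot)$ vanishes. For any other configuration, (\ref{depth}) gives the exact number of applications of $E$ needed to reach them.

We call any piece of a branch, with any root $o$ and read away from the root, a {\it geodesic}. Along a branch, $T(o,y_i)$ is nondecreasing by (\ref{tight}), and
\begin{equation}\label{add}
\big|\,T(y_i,y_j)-[T(o,y_j)-T(o,y_i)]\,\big|\le1\qquad(i\le j).
\end{equation}
The lower bound on $T(y_i,y_j)$ is the triangle inequality for $T+1$. The upper bound follows from (\ref{tight}) and $\delta(e_{y_i},b(y_i))\le1$. This upper bound, a reverse triangle inequality, is what subadditivity alone does not provide.

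From now on the graph is $\Z^2$, the arrows turn clockwise, and their initial directions are independent and uniform. We write $|x|$ for the $\ell^1$ norm, and $c,C$ for positive constants which may change from line to line. We use the following result \cite[Theorem 1.1]{BP}.
\begin{quotation}
Almost surely, the walk from the origin visits every site infinitely often, and $A_n(0)/n$ converges in Hausdorff distance to a deterministic compact convex set $B$ with the origin in its interior.
\end{quotation}
By translation invariance, $\rho$ is almost surely confining.

The weights in (\ref{fpp}) are dependent, with no bound on the range of dependence. We therefore adapt the methods of first-passage percolation instead of quoting its theorems. The first step is an analogue of Kesten's bound on the length of geodesics \cite{Kes}. Let $\ell(x)$ be the number of steps in the branch of $x$ with root $0$.

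\stat{Theorem 2} For $k\ge1$, the probability that some geodesic starts at $0$, has at least $k$ steps, and ends at a site $x$ with $T(0,x)\le ck$, is at most $Ce^{-ck}$. In particular,
\begin{equation}\label{length}
\Prob\{\ell(x)\ge k\}\le Ce^{-ck}\qquad\mbox{for }k\ge C|x|.
\end{equation}

Proof: Fix $K\ge1$ with $B\subset\{|x|<K\}$. Divide the lattice into $m\times m$ squares $Q$ with lower left corners $z_Q$, where $m\ge2$. Call $Q$ good if the first $3m$ circuits from $z_Q$ stay within distance $3Km$ of $z_Q$. This event depends only on the arrows within that distance. By the quoted result, the probability $\eta$ that $Q$ is bad tends to zero as $m\to\infty$.

If $Q$ is good, $y\in Q$ and $|y'-z_Q|>3Km$, then
$$T(y,y')\ge T(z_Q,y')-2m\ge m.$$
By (\ref{add}), $T(o,\cdot)$ increases by at least one along any geodesic from $y$ to $y'$, where $o$ is its root.

Call squares separated if their corners are more than $8Km$ apart. Separated squares are good independently. Every family of squares has a separated subfamily containing a fraction at least $1/M$ of it, where $M$ depends only on $K$. There are at most $C_0^j$ connected families of $j$ squares containing the square of the origin, with $C_0$ an absolute constant. So the probability that one of these families has at least $j/2$ bad squares is at most $(2C_0)^j\eta^{j/2M}$. Fix $m$ so that this is at most $e^{-j}$.

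Take $j=\lceil k/m^2\rceil$ and suppose that no such family exists. The first $j$ squares met by a geodesic from $0$ with at least $k$ steps then include at least $j/2M$ separated good squares. For each of these, follow the geodesic from its first entry into $Q$ until its distance from $z_Q$ exceeds $3Km$. The pieces so obtained are disjoint, and at most one is cut short by the end $x$ of the geodesic. By (\ref{add}), $T(0,x)\ge j/2M-2$. This proves the first assertion, and (\ref{length}) follows from $T(0,x)\le|x|$.

\medskip
Branches of the uniform spanning tree, which describes the steady state, have dimension $5/4$ \cite{Ken}. By Theorem 2, the tree that one particle builds from random arrows has branches of dimension one. So this first stage of self-organization produces a spanning tree, but not the critical one.

Since $\ell(x)\ge|x|$, Theorem 2 also gives
\begin{equation}\label{range}
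\Prob\{A_n(0)\mbox{ contains a site with }|x|\ge k\}\le Ce^{-ck}\qquad\mbox{for }k\ge Cn.
\end{equation}
Let $r(y)$ be the least integer such that $A_2(y)$ lies in $D_y=\{z:|z-y|<r(y)\}$. The event $r(y)>h$ depends only on the arrows at distance less than $h$ from $y$. By (\ref{range}), its probability is at most $Ce^{-ch}$. We need a bound on these radii along paths, of the kind known for greedy lattice animals \cite{CGGK}.

\stat{Lemma 3} With probability at least $1-C\exp(-ck^{1/7})$, every self-avoiding path $\gamma$ from $0$ with at most $k$ steps satisfies $\sum_{y\in\gamma}r(y)^4\le Ck$.

Proof: Let $n_h$ count the sites of $\gamma$ with $r(y)>h$. The sum is at most $k+1+15\sum_{h\ge1}h^3n_h$. It suffices to show that $n_h\le k/h^5$ for all $h$ above a constant $h_0$.

For $h>k^{1/7}$, all $n_h$ vanish unless some site within distance $k$ of the origin has $r(y)>k^{1/7}$. This has probability at most $Ck^2\exp(-ck^{1/7})$.

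For $h_0\le h\le k^{1/7}$, divide the lattice into squares of side $a=h^7$. Record the square occupied by $\gamma$ after every $a$ steps, and add the eight squares around it. In this way $\gamma$ is covered by one of at most $9^{k/a}$ fixed sets, each with at most $18ka$ sites.

If $n_h>k/h^5$, then one of the $4h^2$ residue classes of $\Z^2$ modulo $2h$ contains more than $s=k/4a$ sites of this set with $r(y)>h$. Within a class, these events are independent and have probability $q\le Ce^{-ch}$. By the binomial tail bound, the total probability is at most
$$4h^2\,9^{4s}\,(72e\,a^2q)^s\le4h^2e^{-chs}\le 4h^2\exp(-ck^{1/7}),$$
provided that $h_0$ is large. Summing over $h$ completes the proof.

\stat{Theorem 3} For $R=|x|\ge2$ and $s\ge0$,
\begin{equation}\label{conc}
\Prob\{|T(0,x)-\Ex T(0,x)|\ge s\}\le Ce^{-cs^2/R}+Ce^{-cR^{1/7}},
\end{equation}
and
\begin{equation}\label{var}
\Var T(0,x)\le \frac{CR}{\log R}.
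\end{equation}

Proof: Write $T=T(0,x)$, and let $y_0,\dots,y_\ell$ be the branch of $x$. Put
$$\alpha_z=3\,\#\{i:\ z\in D_{y_i}\}.$$
Let $\rho'$ be another confining configuration, with passage time $T'$. Evaluate the chain $b(y_0),\dots,b(y_\ell)$ of $\rho$ with the weights of $\rho'$. By Theorem 1, the weight of its $i$th link changes only if an arrow in $D_{y_i}$ changes, and then by at most two. A change of the arrow at the origin alters the starting edge, at an extra cost of at most one. Hence
\begin{equation}\label{cert}
T'\le T+\sum_{z:\ \rho'(z)\ne\rho(z)}\alpha_z .
\end{equation}

Each $D_{y_i}$ has at most $Cr(y_i)^2$ sites. It meets at most $Cr(y_i)^2$ of the sets $D_{y_j}$ with $r(y_j)\le r(y_i)$, because the sites $y_j$ are distinct. Therefore
$$\sum_z\alpha_z^2=9\sum_{i,j}|D_{y_i}\cap D_{y_j}|\le C\sum_i r(y_i)^4 .$$
By (\ref{length}) and Lemma 3, for every $k\ge CR$ this is at most $Ck$ with probability at least $1-C\exp(-ck^{1/7})$. In particular,
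\begin{equation}\label{mom}
\Ex\sum_z\alpha_z\le\Ex\sum_z\alpha_z^2\le CR .
\end{equation}

To prove (\ref{conc}), we follow Talagrand \cite{T95}. His convex distance inequality \cite[Theorem 4.1.1]{T95} implies the following for subsets $U,U'$ of a finite product space. Suppose that for each $\rho\in U$ there are numbers $\alpha_z\ge0$ with $\sum\alpha_z^2\le\Lambda$ and $\sum_{z:\rho'(z)\ne\rho(z)}\alpha_z\ge s$ for all $\rho'\in U'$. Then
$$\Prob(U)\,\Prob(U')\le e^{-s^2/4\Lambda}.$$

Let $\cal G$ be the event that the first $R$ circuits stay within distance $CR$ of the origin, $\ell(x)\le CR$, and $\sum_ir(y_i)^4\le CR$. For suitable constants, (\ref{length}), (\ref{range}) and Lemma 3 show that $\cal G$ fails with probability at most $C\exp(-cR^{1/7})$. The event $\cal G$, and the values of $T$ and $\alpha$ on it, are determined by the arrows in a fixed finite box. Every configuration in that box has positive probability, and so has a confining extension.

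Thus (\ref{cert}) lets us take $U={\cal G}\cap\{T\le a\}$ and $U'={\cal G}\cap\{T\ge a+s\}$, with $\Lambda=CR$. Choosing first $a$ and then $a+s$ to be a median gives (\ref{conc}) with the median in place of the mean. Since $0\le T\le R$, it follows that the mean and median differ by $O(\sqrt R)$. This proves (\ref{conc}).

For (\ref{var}) we use the averaging idea of Benjamini, Kalai and Schramm \cite{BKS}. Let $Q$ be an $m\times m$ square containing the origin, with $m=\lceil R^{1/4}\rceil$, and put
$$F=m^{-2}\sum_{y\in Q}T(y,y+x).$$
Then $|F-T|\le4m$, so it suffices to bound $\Var F$.

Code each arrow by two fair bits, and let $\partial_jF$ be the change in $F$ when bit $j$ is flipped. Talagrand's inequality \cite[Theorem 1.5]{T94} bounds the variance of a function of finitely many fair bits by
$$C\sum_j\frac{\|\partial_jF\|_2^2}{1+\log(\|\partial_jF\|_2/\|\partial_jF\|_1)} .$$
Separating the terms in which the ratio of norms exceeds $\lambda>1$ gives
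\begin{equation}\label{l1l2}
\Var F\le\frac{C}{\log\lambda}\sum_j\|\partial_jF\|_2^2+C\lambda^2\sum_j\|\partial_jF\|_1^2 .
\end{equation}
This extends to infinitely many bits by martingale convergence, since conditioning on finitely many of them does not increase the norms.

Let $\bar\alpha_z$ be the average over $y\in Q$ of the numbers $\alpha_z$ defined for $T(y,y+x)$. If bit $j$ belongs to the site $z$, then $\partial_jF\le\bar\alpha_z$ by (\ref{cert}). The law of $\partial_jF$ is symmetric, so $\|\partial_jF\|_p^p\le2\Ex\bar\alpha_z^p$ for $p=1,2$. By (\ref{mom}) and convexity,
\begin{equation}\label{sums}
\sum_j\|\partial_jF\|_1\le CR,\qquad\sum_j\|\partial_jF\|_2^2\le CR .
\end{equation}

It remains to show that each $\|\partial_jF\|_1$ is small. By translation invariance, $\Ex\bar\alpha_z=m^{-2}\Ex\sum_{z'\in J}\alpha_{z'}$, where $J=z-Q$. Outside an event of probability at most $C\exp(-cm^{1/8})$, the following two statements hold.
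\begin{quotation}
\noindent(i) Every site $y$ satisfies $r(y)\le\max(m^{1/8},{\rm dist}(y,J))$.

\noindent(ii) No geodesic has more than $Cm$ sites within distance $m$ of $J$.
\end{quotation}
The first follows from the tail of $r$. For the second, apply Theorem 2 to the piece of the geodesic between its first and last such sites. This piece has passage time at most $6m$, and there are at most $9m^2$ choices of its starting site.

Under (i), a set $D_y$ meets $J$ only if $r(y)\le m^{1/8}$. Together with (ii), this gives $\sum_{z'\in J}\alpha_{z'}\le Cm^{5/4}$. By (\ref{mom}) and the Cauchy--Schwarz inequality, the exceptional event contributes at most $Cm\sqrt R\exp(-cm^{1/8})\le C$ to the expectation of this sum. Hence $\|\partial_jF\|_1\le Cm^{-3/4}$ for every $j$.

By (\ref{sums}), the last sum in (\ref{l1l2}) is at most $CRm^{-3/4}$. Taking $\lambda=m^{1/4}$ proves (\ref{var}).

\medskip
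Theorem 3 controls $T$ around its mean. To obtain an error term in the shape theorem, we must also compare the mean with its limit. For independent weights this was done by Alexander \cite{Alex} and Tessera \cite{Tes}. Here we combine (\ref{add}) with Burago's method of halving a path \cite{Bur}. Put
$$\mu(x)=\inf\{s>0:\ x\in sB\},\qquad\varepsilon(R)=\sqrt{R\log R},$$
and let $|B|$ be the area of $B$.

\stat{Theorem 4} For every $p>0$ there is a constant $C_p$ such that, for $|x|\ge2$,
\begin{equation}\label{rate}
\Prob\{|T(0,x)-\mu(x)|>C_p\,\varepsilon(|x|)\}\le C_p|x|^{-p}.
\end{equation}
Let $V_t$ be the set visited in the first $t$ steps, and put $R_t=(3t/4|B|)^{1/3}$. Almost surely, for all large $t$,
\begin{equation}\label{shape}
\big(R_t-Ct^{1/6}\sqrt{\log t}\,\big)B\cap\Z^2\ \subset\ V_t\ \subset\ \big(R_t+Ct^{1/6}\sqrt{\log t}\,\big)B .
\end{equation}
In particular, $|V_t|=|B|^{1/3}(3t/4)^{2/3}+O(\sqrt{t\log t})$.

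Proof: The function $H(x)=\Ex T(0,x)+1$ is subadditive and Lipschitz. Hence $\bar\mu(x)=\lim H(nx)/n$ exists, satisfies $\bar\mu\le H$, and extends to a convex positively homogeneous function on the plane. By (\ref{range}), $\bar\mu(x)\ge c|x|$.

We claim that, for $R=|x|$ large,
\begin{equation}\label{half}
2H(x)\le H(2x)+C\varepsilon(R).
\end{equation}
By (\ref{length}), (\ref{conc}) and a union bound, there is a confining configuration with two properties. First, the branch of $2x$ stays within distance $CR$ of the origin. Second,
$$|T(y,y')-H(y'-y)|\le C\varepsilon(R)$$
for all $y,y'$ within that distance. For pairs with $|y-y'|\le\sqrt R$ this bound is automatic, so (\ref{conc}) is needed only for the others.

Parametrize the branch as a continuous curve on $[0,1]$. For a point $(a_1,a_2,a_3)$ of the unit sphere, cut $[0,1]$ into consecutive intervals of lengths $a_1^2,a_2^2,a_3^2$. Add the three increments of the curve with the signs of $a_1,a_2,a_3$. This defines an odd continuous map from the sphere to the plane, which has a zero by the Borsuk--Ulam theorem. At a zero, the increments fall into two groups, each with sum $x$.

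Move the cuts to the nearest sites of the branch, and call the new increments $z_1,z_2,z_3$. Each group now has sum $x+O(1)$, so subadditivity gives
$$2H(x)\le H(z_1)+H(z_2)+H(z_3)+C.$$
By (\ref{add}), the passage times of the three pieces add up to at most $T(0,2x)+3$. Replacing each of these four passage times by the corresponding value of $H$ proves (\ref{half}).

Iterating (\ref{half}) gives
$$H(x)\le\bar\mu(x)+C\sum_{i\ge0}2^{-i}\varepsilon(2^iR)\le\bar\mu(x)+C\varepsilon(R).$$
With (\ref{conc}), this proves (\ref{rate}) for $\bar\mu$. By the Borel--Cantelli lemma, almost surely $|T(0,x)-\bar\mu(x)|\le C\varepsilon(|x|)$ for all but finitely many $x$. So, for large $n$,
\begin{equation}\label{An}
\{\bar\mu\le n-C\varepsilon(n)\}\cap\Z^2\subset A_n(0)\subset\{\bar\mu\le n+C\varepsilon(n)\}.
\end{equation}
Since $A_n(0)/n$ converges to $B$, it follows that $\bar\mu=\mu$.

By (\ref{odo}) and (\ref{Tmin}), $u_n(x)$ differs from $4(n-T(0,x))^+$ by at most $4$, and both vanish outside $A_n(0)$. The time needed for $n$ circuits is therefore
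$$\sum_xu_n(x)=4\int(n-\mu(x))^+dx+O(n^2\varepsilon(n))=\frac43|B|\,n^3+O(n^2\varepsilon(n)).$$
If exactly $n$ circuits have been completed at time $t$, then $n=R_t+O(t^{1/6}\sqrt{\log t})$ and $A_n(0)\subset V_t\subset A_{n+1}(0)$. Now (\ref{shape}) follows from (\ref{An}), and counting lattice points gives the formula for $|V_t|$.

\medskip
Theorem 4 also gives the transient counterpart of the formula $G_{ij}=[\Delta^{-1}]_{ij}$ of \cite{Pr} for the mean number of full rotations at $j$ caused by a particle dropped at $i$. Drop the particle on an $L\times L$ lattice with independent uniform arrows, and extend the arrows to $\Z^2$. The particle leaves after completing $\min_xT(i,x)$ circuits, where $x$ runs over the exterior sites adjacent to the lattice. By (\ref{odo}), (\ref{rate}) and a union bound, with probability tending to one the number of full rotations at $j$ is
$$\Big(\min_x\mu(x-i)-\mu(j-i)\Big)^++O(\sqrt{L\log L}),$$
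simultaneously for all $i$ and $j$. The logarithmic Green function of the steady state is thus replaced by a cone.

Theorem 1 requires neither planarity nor a particular order of turning. The proofs of Theorems 2--4 use the clockwise order only through the result quoted from \cite{BP}, so they apply to any other cyclic order on the square lattice for which that result is established. The representation (\ref{fpp}) leads one to expect the Kardar--Parisi--Zhang law $\Var T(0,x)\approx|x|^{2/3}$. For uniform arrows this remains unproved.

\end{document}
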